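# Estimation and Learning under Per-Attribute Differential Privacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Differential privacy is expensive when records are long: under pure privacy, basic tasks on records of $d$ attributes need a sample size proportional to $d$. Per-attribute privacy, which protects each entry of the data matrix separately, is known to be cheaper for a few tasks whose structure is aligned with the attributes. We show that no such structure is needed. Every estimator based on $m$ records, with values in any metric space, can be made purely $\varepsilon$-private per attribute using $m(md)^{o(1)}/\varepsilon$ records, with its error inflated by a factor $(md)^{o(1)}$. Hence the VC dimension determines the sample complexity of classification up to subpolynomial factors. For parameters in a Hilbert space, a second construction loses only logarithmic factors. It gives excess risk $\mathrm{polylog}(nd)/\sqrt{\varepsilon n}$ for convex learning from $n$ records in any dimension. We also bound the maximum error for arbitrary query workloads, answering a question of Ghazi, Kumar, Manurangsi and Steinke up to a subpolynomial factor. The mechanisms are not computationally efficient.

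## 1 Introduction

A private data analysis begins with a choice of what is to be hidden. In the usual form of differential privacy (Dwork et al., 2006), this is a person's entire record. Records such as genotypes, documents and browsing histories have very many attributes, and the choice is then costly. With $d$ binary attributes, pure privacy requires $\Omega(d)$ records to release the attribute means (Hardt and Talwar, 2010), to minimize a convex loss (Bassily et al., 2014), or to learn some classes of VC dimension one (Feldman and Xiao, 2015).

A finer guarantee hides each single attribute of each person (Kifer and Machanavajjhala, 2011). Its cost is well understood when one designated attribute is sensitive and the others are public. Classification is then governed by the VC dimension (Chaudhuri and Hsu, 2011; Beimel et al., 2013), and convex optimization has dimension-free rates (Ghazi et al., 2024). Those methods use the public attributes freely, so they do not protect all attributes at once. General conversions of estimators into private ones (e.g., Nissim et al., 2007; Asi et al., 2023; Afzali et al., 2026) protect whole records and are subject to the lower bounds above.

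The closest work is that of Ghazi et al. (2023), who protect all attributes simultaneously. They reduce the dependence on $d$ to $\log d$ for histograms. They also obtain gains for robust halfspaces and for queries that each read few attributes. Their workload bounds control averages of errors, and they pose the corresponding bound on the maximum error as an open problem. Each of their algorithms uses the way its task decomposes over the attributes. To our knowledge, nothing better than record-level privacy was available for general classifiers, losses or queries, whose value on a record may change completely when one attribute changes.

Our main contribution is to remove the polynomial dependence on $d$ for all of these tasks, and for every estimation problem whose loss is a metric. The argument starts from a count. An estimator that sees $m$ of the $n$ records sees only about $mr/n$ of any $r$ altered entries. The datasets near a given one therefore have few substantially different answers. We turn this local count into a private mechanism in two ways, one for Hilbert spaces and one for arbitrary metric spaces.

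Several tools are borrowed. The count is a form of the sampling argument of Maurey and of Blum et al. (2008). The first construction uses the exponential mechanism with distance scores (McSherry and Talwar, 2007; Asi and Duchi, 2020) and the $M^*$ bound of convex geometry (Vershynin, 2018). Random projections were used for pure privacy by Nikolov (2023). The second construction iterates a distance-penalized envelope of output distributions, combined with region growing (Awerbuch, 1985). Such envelopes appear in Borgs et al. (2018), and Fitzsimons (2026) combined one with Maurey sampling to obtain the square-root rate for record-level query release.

Section 2 states the problem. Section 3 gives two negative results and then treats Hilbert spaces and convex learning. Section 4 treats general estimators, classification and query release. Section 5 compares sample sizes, and Section 6 discusses what remains open. All proofs are in the Appendix.

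## 2 Notation, assumptions, and problem statement

### 2.1 Per-attribute privacy

Let $\Sigma$ be an alphabet of size $q\ge2$. Records lie in $\mathcal Z=\Sigma^d$ and datasets in $\mathcal X=\mathcal Z^n$, with $n\ge2$. Write $H(x,z)$ for the number of entries, out of $nd$, in which two datasets differ. We use the same notation for tuples of records of any length. A randomized mechanism $M$ is *$\varepsilon$-private per attribute*, or simply *$\varepsilon$-private*, if

$$\mathbb P\{M(x)\in E\}\le e^{\varepsilon H(x,z)}\,\mathbb P\{M(z)\in E\}\tag{1}$$

for all $x,z\in\mathcal X$ and all events $E$. Throughout, $0<\varepsilon\le1$ and $\Lambda=\log(endq)$. The letter $C$ denotes absolute constants whose values may change.

We use the standard facts that privacy parameters add under adaptive composition and are preserved by post-processing. We also use the following form of the exponential mechanism. Let $\mathcal S$ be a family of nonempty subsets of $\mathcal X$ that does not depend on the data, and put $H(x,S)=\min_{z\in S}H(x,z)$. Selecting $S\in\mathcal S$ with probability proportional to $\exp\{-\varepsilon H(x,S)/2\}$ is $\varepsilon$-private. With probability at least $1-e^{-t}$, the selected set satisfies

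$$H(x,S)\le\min_{S'\in\mathcal S}H(x,S')+2(\log|\mathcal S|+t)/\varepsilon.\tag{2}$$

### 2.2 Estimation problems

Let $(\Theta,\rho)$ be a metric or pseudometric space. An estimator $T:\mathcal Z^m\to\Theta$ is *$\alpha$-accurate for $(P,\theta)$* if $\rho(T,\theta)\le\alpha$ with probability at least $0.9$ when its inputs are independent draws from $P$. We make no assumption on how $T$ depends on the attributes. The problem is to attain comparable accuracy under (1) with as few records as possible.

We write $P_x$ for the empirical distribution of $x$. For a tuple $I$ of row indices, $x_I$ is the corresponding tuple of records.

## 3 Estimation in Hilbert spaces

### 3.1 Difficulty of protecting every attribute

Two obstacles limit any general result.

**Theorem 1.** *Let $\Sigma=\{0,1\}$.*

*(i) For every $m\ge3$ there is a parameter that can be recovered exactly from $m$ records with probability at least $0.9$, but whose $\varepsilon$-private recovery with probability $1/2$ requires $n\ge m\log(d/4)/(12\varepsilon)$.*

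*(ii) Let $n\le2^{d/8}$, and let $M:\mathcal X\to\mathcal Z$ be $1$-private. There is a distribution $P$ such that, for $X\sim P^n$, the output $M(X)$ lies in the support of $P$ with probability at most $2^{2-d/4}$.*

By (i), an overhead of order $\varepsilon^{-1}\log d$ in sample size is necessary. Part (ii) concerns a task that needs only one record without privacy. It also shows that some loss of accuracy is necessary. Put a record at distance $1$ from each set containing it, and let all other nonzero distances be $2$. One record then estimates the support with error $1$, whereas private estimation with error below $2$ needs exponentially many records.

What makes positive results possible is the following count.

**Proposition 1.** *Let $I$ be a random $m$-tuple of row indices in which each row occurs $m/n$ times in expectation. Let $T:\mathcal Z^m\to\Theta$, $\mathcal D\subseteq\mathcal X$ and $f:\mathcal D\to\Theta$ satisfy*

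$$\mathbb P\{\rho(T(z_I),f(z))\le\alpha\}\ge3/4\qquad\text{for all }z\in\mathcal D.$$

*Put $\gamma=10(m/n)\log(mdq)$. For every $x\in\mathcal X$ and real $r\ge0$, the set $\{z\in\mathcal D:H(x,z)\le r\}$ can be split into at most $e^{\gamma r}$ cells, on each of which $f$ has diameter at most $4\alpha$.*

The rate $\gamma$ depends on $d$ only through a logarithm. The total number of possible answers may still be $q^{md}$, so a single application of (2) does not suffice.

### 3.2 Parameters estimable at the root-$m$ rate

Let $f$ map $\mathcal X$ into the unit ball of a normed space, and let $\sigma\ge1$. We call $f$ *$\sigma$-samplable* if it satisfies the following.

**Assumption 1.** For every $m\ge1$ there is a map $T_m$ from $\mathcal Z^m$ into the unit ball such that $\mathbb E\|T_m(x_I)-f(x)\|^2\le\sigma^2/m$ for all $x\in\mathcal X$. Here $I$ consists of $m$ independent uniform indices.

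For example, the empirical mean of any map from records into the unit ball of a Hilbert space is $1$-samplable.

Suppose that the space is a Hilbert space. The span of $f(\mathcal X)$ is finite-dimensional, and we identify it with a Euclidean space. Replacing $f$ by $f/\sigma$, we may take $\sigma=1$. Put $s=\lceil\log_2(nd)\rceil$, $\varepsilon_0=\varepsilon/(s+1)$ and $S_{-1}=\mathcal X$. For $j=0,\dots,s$, do the following.

1. Draw a matrix $G_j$ with $2^j$ rows and independent standard normal entries.
2. Discard every $z\in S_{j-1}$ with $\|G_jf(z)\|_\infty>4\Lambda$. If nothing remains, stop and return $0$.
3. Group the remaining datasets by the integer vector $\lfloor nG_jf(z)\rfloor$.
4. Select one group $S_j$ by the exponential mechanism of Section 2.1 with parameter $\varepsilon_0$.

Finally, return $f(z)$ for the first $z\in S_s$ in a fixed order.

**Theorem 2.** *Under Assumption 1 in a Hilbert space, this mechanism is $\varepsilon$-private, and for every $x\in\mathcal X$,*

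$$\mathbb E\|M(x)-f(x)\|^2\le\frac{C\sigma^2\Lambda^7}{\varepsilon n}.$$

**Remark 1.** The sets $S_j$ may drift to a distance of order $2^j\Lambda/\varepsilon_0$ from the data, and eventually every record may be altered. At each stage, however, the projections already fixed determine $f$ approximately among all datasets at that distance.

### 3.3 Convex learning

Let $\mathcal W$ be a closed convex set of diameter at most $1$ in a Hilbert space. For each record $u$, let $\ell(\cdot,u)$ be convex and $1$-Lipschitz on $\mathcal W$. Its dependence on $u$ is arbitrary. Put $\mathcal L_P(w)=\mathbb E_{u\sim P}\,\ell(w,u)$.

**Theorem 3.** *There is an $\varepsilon$-private mechanism which, given $n$ independent records from any $P$, returns $\hat w\in\mathcal W$ with*

$$\mathbb E\,\mathcal L_P(\hat w)-\inf_{w\in\mathcal W}\mathcal L_P(w)\le\frac{C\Lambda^4}{\sqrt{\varepsilon n}}.$$

Up to logarithms, this is the rate that Ghazi et al. (2024) obtain for empirical risk with one sensitive attribute under approximate privacy. Here every attribute is protected, under pure privacy.

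## 4 Estimation in general metric spaces

### 4.1 Arbitrary estimators

A general metric space has no useful random projections. We instead begin with a mechanism that ignores the data and succeeds with exponentially small probability. We then reduce the exponent repeatedly.

**Proposition 2.** *Let $\mathcal D\subseteq\mathcal X$, $f:\mathcal D\to\Theta$, $a\ge0$ and $\gamma>0$. Suppose that, for all $x\in\mathcal X$ and $r\ge0$, the set $\{z\in\mathcal D:H(x,z)\le r\}$ splits into at most $e^{\gamma r}$ cells on which $f$ has diameter at most $a$. Let $\mathcal Y\subseteq\Theta$ be a finite set containing a point within $a$ of each value of $f$. Let $J\ge1$ and $K\ge2$ be integers with $K^J\ge\log|\mathcal Y|$.*

*For each $\beta\in(0,1)$, there is a mechanism with values in $\mathcal Y$ and privacy parameter at most $C\gamma\{2^J+\log(K/\beta)\}$ such that*

$$\mathbb P\{\rho(M(x),f(x))>(J+1)Ka\}\le\beta\qquad\text{for all }x\in\mathcal D.$$

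Combining the two propositions gives the general conversion.

**Theorem 4.** *Let $T:\mathcal Z^m\to\Theta$, $\alpha\ge0$ and $\beta\in(0,1)$. Put $J=\lceil\sqrt{\log_2(mdq)}\,\rceil$ and $K=2^J$, and suppose that*

$$n\ge Cm\{K+\log(1/\beta)\}\log(mdq)/\varepsilon.\tag{3}$$

*There are $\varepsilon$-private mechanisms $M$ and $M'$, with values in the range of $T$, having the following properties.*

*(i) If $T$ is $\alpha$-accurate for $(P,\theta)$ and $X\sim P^n$, then $\rho(M(X),\theta)\le CJK\alpha$ with probability at least $1-\beta$.*

*(ii) If $x$ is a fixed dataset and $T$ is $\alpha$-accurate for $(P_x,\theta)$, then $\rho(M'(x),\theta)\le CJK\alpha$ with probability at least $1-\beta$.*

**Remark 2.** For a fixed alphabet, $K=(md)^{o(1)}$. Neither the dimension nor the metric entropy of $\Theta$ appears in the theorem. For constant $\beta$, the sample size in (3) is optimal up to a factor $(md)^{o(1)}$, by Theorem 1(i). Privacy holds for all datasets, whether or not a statistical model is correct.

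### 4.2 Classification

**Theorem 5.** *Let $\mathcal A$ be a class of subsets of $\mathcal Z$ with VC dimension $v\ge1$, and let $\beta\in(0,1)$. There is an $\varepsilon$-private mechanism which, given $n$ independent records from any $P$, returns a distribution $\hat P$ such that, with probability at least $1-\beta$,*

$$\max_{A\in\mathcal A}\Big|\sqrt{\hat P(A)}-\sqrt{P(A)}\Big|\le\eta,\qquad \eta=e^{C\sqrt\Lambda}\sqrt{\frac{v\log(e/\beta)}{\varepsilon n}}.$$

Now take binary attributes, the last being a label, and a class of classifiers with VC dimension $v$. The sets of records on which these classifiers err also have VC dimension $v$. Let $\hat h$ minimize the error under $\hat P$, and let $e_*$ be the smallest error in the class under $P$. Theorem 5 gives $\sqrt{\mathrm{err}_P(\hat h)}\le\sqrt{e_*}+2\eta$, that is,

$$\mathrm{err}_P(\hat h)\le e_*+4\eta\sqrt{e_*}+4\eta^2.$$

The optimal rates without privacy are $v/n$ in the realizable case and $\sqrt{v/n}$ in the agnostic case. For constant $\varepsilon$ and $\beta$, a proper learner therefore attains both rates within a factor $(nd)^{o(1)}$ while protecting the label and every feature.

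### 4.3 Joint release of statistical queries

Let $\mathcal Q$ be any finite family of functions $\phi:\mathcal Z\to[0,1]$. The answer to $\phi$ on $x$ is $\phi(x)=n^{-1}\sum_i\phi(x_i)$.

**Theorem 6.** *There are $\varepsilon$-private mechanisms returning answers $(y_\phi)_{\phi\in\mathcal Q}$ with the following guarantees on every dataset $x$.*

*(i) The first satisfies*
$$\mathbb E\max_\phi|y_\phi-\phi(x)|\le e^{C\sqrt\Lambda}\sqrt{\frac{\log(2|\mathcal Q|)}{\varepsilon n}}.$$

*(ii) The second satisfies, with probability at least $0.9$,*
$$\max_\phi|y_\phi-\phi(x)|\le C\sqrt{\frac{\Lambda^9\log^{13}(2|\mathcal Q|)}{\varepsilon n}}.$$

**Remark 3.** For $k$-way marginals of binary attributes, Ghazi et al. (2023) obtain the bound $O\big(k^{3/4}\sqrt{\log d/(\varepsilon n)}\big)$. It holds for the average error over any $\lfloor d/k\rfloor$ marginals on disjoint attributes, under the weaker concentrated form of (1). Their open problem asks for a bound on the maximum error.

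Part (i) gives maximum error $e^{C\sqrt\Lambda}\sqrt{k/(\varepsilon n)}$. This is within a subpolynomial factor of their bound for all $k$, and smaller once $k\ge e^{C\sqrt\Lambda}$ with $C$ large enough. Part (ii) gives $\mathrm{poly}(k,\Lambda)/\sqrt{\varepsilon n}$. We do not recover their exact logarithmic factor for small $k$.

## 5 Illustration

The table gives worst-case sample sizes for binary attributes, $\varepsilon=1$, and a small constant error. The record-level entries are the pure-privacy lower bounds cited in Section 1.

| Task | Record-level | Per attribute |
|---|---|---|
| Learning a class of constant VC dimension | $\Omega(d)$ | $2^{O(\sqrt{\log d})}$ |
| Convex Lipschitz learning | $\Omega(d)$ | $O(\log^8d)$ |
| Maximum error over $\mathrm{poly}(d)$ queries | $\Omega(d)$ | $O(\log^{22}d)$ |

The last column is unchanged if the classifiers, losses or queries are composed with an arbitrary permutation of $\{0,1\}^d$. Such a permutation generally destroys any relation between the task and individual attributes.

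## 6 Discussion

We have shown that protecting every attribute separately has no polynomial cost in $d$ for metric estimation, binary classification, convex learning or query release. Theorem 1(ii) shows that this does not extend to all statistical tasks. The guarantee is also weaker than record-level privacy, since a secret spread over $k$ attributes is protected only at level $k\varepsilon$.

Two matters remain open. First, we do not know whether the subpolynomial factors in Theorems 4 and 5 can be made polylogarithmic. They arise because each round in Proposition 2 doubles the privacy parameter. Second, our mechanisms range over all datasets and take exponential time. It would be useful to identify broad classes of problems for which the same sample sizes can be attained efficiently.

## Appendix: Proofs

### Proof of Theorem 1

(i) For $j=1,\dots,d$, let $P_j$ give mass $3/m$ to the $j$th unit vector and the remaining mass to zero. A sample of size $m$ reveals $j$ with probability at least $1-e^{-3}>0.9$.

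Suppose that $M$ recovers each $j$ with probability at least $1/2$. By Markov's inequality, $H(X,0)\le12n/m$ with probability at least $3/4$. Both events hold with probability at least $1/4$, so (1) gives $\mathbb P\{M(0)=j\}\ge e^{-12\varepsilon n/m}/4$. Summing over $j$ proves the claim.

(ii) Let $P$ be the empirical distribution of a list of $N=\lceil2^{d/2}\rceil$ independent uniform records. With probability at least $1-n^2/N$, the sample uses distinct positions of the list. Given such positions, $X$ is uniform on $\mathcal X$, and the unused records are independent of $M(X)$. The output equals an unused record with probability at most $N2^{-d}$.

Fix all rows except the $i$th, and regard $M$ as a function of that row. By (1),
$$\mathbb P\{M(u)=y\}\ge e^{-H(u,y)}\,\mathbb P\{M(y)=y\}.$$
Summing over $u$ and $y$ gives $2^d\ge(1+e^{-1})^d\sum_y\mathbb P\{M(y)=y\}$. Hence $\mathbb P\{M(X)=X_i\}\le(3/4)^d$. Averaged over $P$, the success probability is at most
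$$n^2/N+N2^{-d}+n(3/4)^d\le2^{2-d/4}.\qquad\square$$

### Proof of Proposition 1

Choose a maximal collection $z^1,\dots,z^N$ in the given set whose $f$-values are pairwise more than $2\alpha$ apart. Assign each dataset in the set to a member whose $f$-value is within $2\alpha$ of its own. This produces $N$ cells of the required diameter, so it remains to bound $N$. Note that $\mathbb E H(z_I,z'_I)=(m/n)H(z,z')$ for all datasets $z,z'$.

Suppose first that $r<n/(4m)$ and $N\ge2$. Then $z^1_I=z^2_I$ with probability greater than $1/2$. Both estimates are within $\alpha$ of their targets with probability at least $1/2$. These events intersect, contradicting the separation. Thus $N\le1$.

Now let $r\ge n/(4m)$. Let $E_i$ be the event that
$$\rho(T(z^i_I),f(z^i))\le\alpha\quad\text{and}\quad H(z^i_I,x_I)\le2mr/n.$$
Markov's inequality gives $\mathbb P(E_i)\ge1/4$. For fixed $I$, the tuples $z^i_I$ for which $E_i$ holds are distinct, by the separation. At most $(mdq)^{2mr/n}$ tuples lie within distance $2mr/n$ of $x_I$. Taking expectations gives $N\le4(mdq)^{2mr/n}$. Since $4\le(mdq)^{8mr/n}$, we obtain $N\le e^{\gamma r}$. $\square$

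### Two useful lemmas

For a finite Euclidean set $U$, put $\omega(U)=\mathbb E\max_{u\in U}|\langle g,u\rangle|$, where $g$ is standard normal.

**Lemma 1.** *Let $f$ be $1$-samplable in a Hilbert space. For every $x$ and $r\ge0$, the set $U_r=\{f(z)-f(z'):H(x,z)\le r,\ H(x,z')\le r\}$ satisfies $\omega(U_r)\le C\Lambda^{3/2}\sqrt{r/n}$.*

*Proof.* Let $N(t)$ be the covering number at radius $t$ of $\{f(z):H(x,z)\le r\}$. For $n^{-1/2}\le t\le2$, take $m=\lceil64/t^2\rceil\le68n$ and $\alpha=t/4$. By Markov's inequality, Proposition 1 applies with $\mathcal D=\mathcal X$. It gives $\log N(t)\le C\Lambda r/(nt^2)$.

For smaller $t$, counting datasets gives $\log N(t)\le\Lambda r$. Dudley's inequality $\omega(U_r)\le C\int_0^2\sqrt{\log N(t)}\,dt$ completes the proof. $\square$

The next lemma is a standard form of the $M^*$ bound.

**Lemma 2.** *Let $G$ be a standard Gaussian matrix with $k$ rows, and put*
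$$W=\max_{u\in U}\big|k^{-1}\|Gu\|_1-\sqrt{2/\pi}\,\|u\|\big|.$$
*Then $\mathbb EW^2\le18\,\omega(U)^2/k$.*

*Proof.* Symmetrization and the contraction principle give $\mathbb EW\le4\omega(U)/\sqrt k$. As a function of $G$ in the Frobenius norm, $W$ is Lipschitz with constant $\max_{u\in U}\|u\|/\sqrt k\le\sqrt{\pi/2}\,\omega(U)/\sqrt k$. The Gaussian Poincaré inequality bounds its variance by the square of this constant. $\square$

### Proof of Theorem 2

Take $\sigma=1$. Given the matrices and the earlier selections, the groups at stage $j$ do not depend on $x$. Privacy follows by composition.

Let $z_{-1}=x$, and let $z_j$ be the first point of $S_j$ nearest to $x$. Since $z_{j-1}$ is independent of $G_j$, it is discarded with probability at most $2^{j+1}e^{-8\Lambda^2}$. The number of groups at stage $j$ is at most $(8n\Lambda+2)^{2^j}\le\exp(2^{j+1}\Lambda)$. If $z_{j-1}$ is retained, (2) with $t=3\Lambda$ gives
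$$H(x,z_j)\le H(x,z_{j-1})+10\Lambda2^j/\varepsilon_0$$
except with probability $e^{-3\Lambda}$. These failure probabilities sum to at most $1/n$. Outside the failure event, the mechanism does not stop early, and
$$H(x,z_j)\le r_j:=20\Lambda2^j/\varepsilon_0\qquad(0\le j\le s).$$
Let $z_{s+1}\in S_s$ be the dataset used for the output. The same bound holds for $j=s+1$, because $r_{s+1}\ge nd$.

For $0\le j\le s$, both $z_j$ and $z_{j+1}$ lie in $S_j$. Hence $u_j=f(z_{j+1})-f(z_j)$ satisfies $\|G_ju_j\|_\infty\le1/n$. It also belongs to the nonrandom set $U_{r_{j+1}}$. Let $W_j$ be the variable of Lemma 2 for this set and $G_j$. Then
$$\|u_j\|\le\sqrt{\pi/2}\,(1/n+W_j),\qquad \mathbb EW_j^2\le\frac{C\Lambda^3r_{j+1}}{n2^j}\le\frac{C\Lambda^5}{\varepsilon n}.$$
Likewise,
$$\|f(z_0)-f(x)\|^2\le(\pi/2)\,\omega(U_{r_0})^2\le C\Lambda^5/(\varepsilon n).$$
Add these $s+2\le C\Lambda$ increments using Minkowski's inequality. The failure event contributes at most $4/n$ to the mean squared error, and the theorem follows. $\square$

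### Proof of Theorem 3

We use the localization scheme of Feldman et al. (2020). For $c\in\mathcal W$, $\lambda>0$ and a distribution $P'$, let $w(P')$ minimize
$$\mathcal L_{P'}(w)+\tfrac\lambda2\|w-c\|^2$$
over $\mathcal W$. Comparison with $c$ gives $\|w(P')-c\|\le2/\lambda$.

Let $P'_m$ be the empirical distribution of $m$ draws from $P'$. We recall the stability argument of Shalev-Shwartz et al. (2010). If replacing one draw moves the minimizer by $\Delta$, then strong convexity of the two objectives gives $\lambda\Delta^2\le2\Delta/m$. Thus $\Delta\le2/(\lambda m)$. By exchangeability, the expected gap between the population and empirical losses of $w(P'_m)$ is at most $2/(\lambda m)$. The same bound then holds for its expected excess regularized risk. Strong convexity yields
$$\mathbb E\|w(P'_m)-w(P')\|^2\le4/(\lambda^2m).\tag{4}$$
In particular, $x\mapsto(\lambda/2)\{w(P_x)-c\}$ is $1$-samplable.

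The theorem is trivial for bounded $n$. Otherwise, form $b=\lceil\log_2n\rceil$ disjoint groups of $\lfloor n/b\rfloor\ge2$ records. On one group, Theorem 2 and (4) give an $\varepsilon$-private point of $\mathcal W$ whose mean squared distance from $w(P)$ is at most $\eta^2/\lambda^2$, where $\eta=C\Lambda^4/\sqrt{\varepsilon n}$.

Fix $\hat w_0\in\mathcal W$. On group $i$, apply this procedure with $c=\hat w_{i-1}$ and $\lambda=2^i\eta$. Call the output $\hat w_i$ and its population target $w_i$. Each entry belongs to at most one group, so the whole procedure is $\varepsilon$-private.

Let $w_0\in\mathcal W$ be any comparator. Then $\mathbb E\|\hat w_i-w_i\|^2\le4^{-i}$ for all $i\ge0$. By the definition of $w_i$,
$$\mathbb E\{\mathcal L_P(w_i)-\mathcal L_P(w_{i-1})\}\le2^{i-1}\eta\,\mathbb E\|w_{i-1}-\hat w_{i-1}\|^2\le2^{1-i}\eta.$$
Also $\mathbb E\{\mathcal L_P(\hat w_b)-\mathcal L_P(w_b)\}\le2^{-b}\le1/n$. Summing bounds the excess risk of $\hat w_b$ by $2\eta+1/n$. $\square$

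### Proof of Proposition 2

We may assume that $\mathcal D$ is nonempty. Put $\delta=\gamma H$. A *$(\lambda,R,L)$-kernel* is a family $(\mu_x)_{x\in\mathcal X}$ of nonnegative measures on $\mathcal Y$ such that

- $\mu_x(\mathcal Y)\le1$ for all $x\in\mathcal X$;
- $\mu_x(y)\le e^{\lambda\delta(x,z)}\mu_z(y)$ for all $x,z\in\mathcal X$ and $y\in\mathcal Y$;
- $\mu_z\{y:\rho(y,f(z))\le R\}\ge e^{-L}$ for all $z\in\mathcal D$.

The uniform distribution is a $(0,a,\log|\mathcal Y|)$-kernel.

*Step 1: improving a kernel.* Take a $(\lambda,R,L)$-kernel. For $z\in\mathcal D$, let
$$B_z(u)=\{y\in\mathcal Y:\rho(y,f(z))\le R+ua\}.$$
The masses $\mu_z(B_z(0)),\dots,\mu_z(B_z(K))$ lie in $[e^{-L},1]$. Hence some $u_z\in\{0,\dots,K-1\}$ satisfies
$$\mu_z(B_z(u_z+1))\le e^{L/K}\mu_z(B_z(u_z)).\tag{5}$$
Let $\pi_z$ be the restriction of $\mu_z$ to $B_z(u_z)$, normalized to have mass one. Define
$$\nu_x(y)=\max_{z\in\mathcal D}e^{-(2\lambda+2)\delta(x,z)}\pi_z(y).$$
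We claim that
$$\nu_x(\mathcal Y)\le5Ke^{L/K}\qquad\text{for all }x\in\mathcal X.\tag{6}$$

Fix $x$ and an integer $j\ge0$. Divide the datasets $z\in\mathcal D$ with $j\le\delta(x,z)<j+1$ according to their cell and their value of $u_z$. This gives at most $Ke^{j+1}$ groups.

Consider a nonempty group with common value $u$, and let $V$ be the union of its balls $B_z(u)$. Since $f$ has diameter at most $a$ on the group, $V\subseteq B_z(u+1)$ for each member $z$. Each $\pi_z$ vanishes outside $V$. For $y\in V$, inequality (5) and the second kernel property give
$$\pi_z(y)\le e^{L/K}\frac{\mu_z(y)}{\mu_z(V)}\le e^{L/K+2\lambda\delta(x,z)}\frac{\mu_x(y)}{\mu_x(V)}.$$
Both denominators are positive by the kernel properties. The maximum over this group therefore contributes at most $e^{L/K-2j}$ to $\nu_x(\mathcal Y)$. Since $\sum_{j\ge0}e^{1-j}<5$, this proves (6).

The triangle inequality gives $\nu_x(y)\le e^{(2\lambda+2)\delta(x,z)}\nu_z(y)$. Also $\nu_z\ge\pi_z$ for $z\in\mathcal D$. Dividing $\nu$ by the constant on the right of (6) thus gives a kernel with parameters
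$$\big(2\lambda+2,\ \ R+(K-1)a,\ \ L/K+\log(5K)\big).$$

*Step 2: iteration.* Starting from the uniform kernel, $J$ improvements give parameters
$$\lambda=2^{J+1}-2,\qquad R=a+J(K-1)a,\qquad L\le1+2\log(5K).$$
In particular, $L/K\le3$.

*Step 3: the mechanism.* Form the distributions $\pi_z$ from this last kernel as in Step 1. Put $t=6+2\log(5K/\beta)$ and
$$\nu_x^*(y)=\max_{z\in\mathcal D}e^{-(2\lambda+2+t)\delta(x,z)}\pi_z(y).$$
Output $y$ with probability $\nu_x^*(y)/\nu_x^*(\mathcal Y)$. Changing one entry changes the numerator and the denominator by a factor of at most $e^{(2\lambda+2+t)\gamma}$ each. This gives the stated privacy parameter.

Let $x\in\mathcal D$, so that $\nu_x^*(\mathcal Y)\ge1$. Because $e^{1/2}<2$, all $z\in\mathcal D$ with $\delta(x,z)\le1/2$ lie in one cell with $x$. Their distributions $\pi_z$ are supported within distance $R+Ka\le(J+1)Ka$ of $f(x)$. Any mass beyond that distance comes from datasets with $\delta(x,z)>1/2$. By (6), it totals at most $e^{-t/2}\cdot5Ke^3=\beta$. $\square$

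### Proof of Theorem 4

(i) Split the data into $N=\lfloor n/m\rfloor$ blocks of $m$ records and ignore the remainder. Let $I$ be a uniformly chosen block. Let $\mathcal D$ consist of the datasets $z$ for which some point of $\Theta$ is within $\alpha$ of $T(z_I)$ with probability at least $3/4$. Fix one such point as $f(z)$.

Proposition 1 applies with $\gamma=10\log(mdq)/N$. Apply Proposition 2 with $a=4\alpha$, failure probability $\beta/2$, and $\mathcal Y$ the range of $T$. Here $\log|\mathcal Y|\le md\log q\le K^J$. By (3), the resulting mechanism is $\varepsilon$-private.

By Hoeffding's inequality, at least three quarters of the block estimates are within $\alpha$ of $\theta$, except with probability $e^{-N/25}\le\beta/2$. On that event, $X\in\mathcal D$. Some block estimate is then within $\alpha$ of both $f(X)$ and $\theta$, so $\rho(f(X),\theta)\le2\alpha$. With probability at least $1-\beta$, the total error is at most $\{4(J+1)K+2\}\alpha$.

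(ii) Use the same construction with $I$ consisting of $m$ independent uniform indices. The hypothesis implies directly that $x\in\mathcal D$ and $\rho(f(x),\theta)\le2\alpha$. $\square$

### Proof of Theorem 5

We use the relative deviation inequalities of Vapnik and Chervonenkis (Boucheron et al., 2005, Theorem 5.1). They imply that, with probability at least $0.9$, the empirical distribution $P_m$ satisfies
$$|P_m(A)-P(A)|\le C\sqrt{\max\{P_m(A),P(A)\}\,\frac{v\log(2m)}m}\qquad\text{for all }A\in\mathcal A.$$
Thus $P_m$ is $C\sqrt{v\log(2m)/m}$-accurate in the pseudometric appearing in the theorem. Take
$$m=\Big\lfloor\frac{\varepsilon n}{e^{C\sqrt\Lambda}\log(e/\beta)}\Big\rfloor,\tag{7}$$
with $C$ large enough for (3), and apply Theorem 4(i). If $m=0$, the claimed bound exceeds $1$ and is trivial. $\square$

### Proof of Theorem 6

(i) By Hoeffding's inequality, the answers on $m$ sampled records are $\sqrt{\log(20|\mathcal Q|)/(2m)}$-accurate in the maximum norm. Apply Theorem 4(ii) with $\beta=1/n$ and $m$ as in (7); the case $m=0$ is again trivial. The error never exceeds $1$, so the bound in expectation follows.

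(ii) We reduce $\ell_p$ to $\ell_2$ by the recursive use of Mazur maps, an idea of Krauthgamer et al. (2025). Composing a samplable map with an $L$-Lipschitz map between unit balls, where $L\ge1$, multiplies $\sigma$ by at most $L$. Call a use of Theorem 2 *successful* if its error is at most $1/2$.

For $p=2^j$, we construct a procedure $A_p$ that takes a $\sigma$-samplable map into the unit ball of $\ell_p$. It uses Theorem 2 at most $3^{j-1}$ times, each on a $16^{j-1}\sigma$-samplable map. If all uses are successful, its error is at most $1/2$. The procedure $A_2$ is Theorem 2 itself.

First, $A_p$ can be refined to reach error $2^{-t}$. Let $g$ be the target map, and let $\Pi$ be the radial retraction onto the unit ball, which is $2$-Lipschitz. Put $y_0=0$ and
$$y_{i+1}=y_i+2^{-i}A_p\big[\Pi\{2^i(g-y_i)\}\big]\qquad(0\le i<t).$$
If all uses are successful, induction gives $\|g(x)-y_i\|_p\le2^{-i}$. This refinement calls $A_p$ $t$ times and multiplies $\sigma$ by at most $2^t$.

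Next, let $\Psi(u)=(u_i|u_i|)_i$, which maps the unit ball of $\ell_{2p}$ onto that of $\ell_p$. For real $b,c$,
$$\tfrac12(b-c)^2\le\big|\,b|b|-c|c|\,\big|\le|b-c|(|b|+|c|).$$
The upper bound and Hölder's inequality show that $\Psi$ is $2$-Lipschitz on the unit ball. The lower bound gives $\|u-u'\|_{2p}^2\le2\|\Psi(u)-\Psi(u')\|_p$ for all $u,u'$. Define $A_{2p}$ by refining $\Psi\circ f$ with $t=3$ and applying $\Psi^{-1}$. This calls $A_p$ three times, multiplies $\sigma$ by at most $16$, and has error at most $1/2$ on success.

Finally, let $p$ be the smallest power of two with $p\ge\max(2,\log_2|\mathcal Q|)$. Then $\|u\|_\infty\le\|u\|_p\le2\|u\|_\infty$ on $\mathbb R^{\mathcal Q}$. By Hoeffding's inequality and a union bound, half the answer vector is $C\sqrt p$-samplable in $\ell_p$.

Refine this vector for $t\le\log_2n$ rounds. Theorem 2 is used at most $B=tp^2$ times, each with $\sigma\le C2^tp^{9/2}$. Give each use privacy parameter $\varepsilon/B$. By Markov's inequality, applied conditionally on the earlier outputs, the probability that some use is unsuccessful is at most
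$$\frac{CB^2\,4^tp^9\Lambda^7}{\varepsilon n}\le\frac{C\,4^tp^{13}\Lambda^9}{\varepsilon n}.$$
Choose the largest integer $t\ge1$ for which the right side is at most $0.1$. If there is none, the claimed bound is trivial. Otherwise $t\le\log_2n$, and twice the refined vector has maximum error at most $2^{1-t}$, which is of the stated order. $\square$

## References

Afzali, M., Ashtiani, H. and Smith, A. (2026). Private evaluation of high-dimensional functions. arXiv:2610.24477.

Asi, H. and Duchi, J. (2020). Instance-optimality in differential privacy via approximate inverse sensitivity mechanisms. *NeurIPS*.

Asi, H., Ullman, J. and Zakynthinou, L. (2023). From robustness to privacy and back. *ICML*.

Awerbuch, B. (1985). Complexity of network synchronization. *Journal of the ACM*, 32.

Bassily, R., Smith, A. and Thakurta, A. (2014). Private empirical risk minimization: efficient algorithms and tight error bounds. *FOCS*.

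Beimel, A., Nissim, K. and Stemmer, U. (2013). Private learning and sanitization: pure vs. approximate differential privacy. *RANDOM*.

Blum, A., Ligett, K. and Roth, A. (2008). A learning theory approach to non-interactive database privacy. *STOC*.

Borgs, C., Chayes, J., Smith, A. and Zadik, I. (2018). Private algorithms can always be extended. Preprint.

Boucheron, S., Bousquet, O. and Lugosi, G. (2005). Theory of classification: a survey of some recent advances. *ESAIM: Probability and Statistics*, 9.

Chaudhuri, K. and Hsu, D. (2011). Sample complexity bounds for differentially private learning. *COLT*.

Dwork, C., McSherry, F., Nissim, K. and Smith, A. (2006). Calibrating noise to sensitivity in private data analysis. *TCC*.

Feldman, V., Koren, T. and Talwar, K. (2020). Private stochastic convex optimization: optimal rates in linear time. *STOC*.

Feldman, V. and Xiao, D. (2015). Sample complexity bounds on differentially private learning via communication complexity. *SIAM Journal on Computing*, 44.

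Fitzsimons, J. (2026). Pure-DP statistical query release at the conjectured square-root rate. arXiv:2607.20418.

Ghazi, B., Kamath, P., Kumar, R., Manurangsi, P., Meka, R. and Zhang, C. (2024). On convex optimization with semi-sensitive features. *COLT*. arXiv:2406.19040.

Ghazi, B., Kumar, R., Manurangsi, P. and Steinke, T. (2023). Algorithms with more granular differential privacy guarantees. *ITCS*. arXiv:2209.04053.

Hardt, M. and Talwar, K. (2010). On the geometry of differential privacy. *STOC*.

Kifer, D. and Machanavajjhala, A. (2011). No free lunch in data privacy. *SIGMOD*.

Krauthgamer, R., Petruschka, N. and Sapir, S. (2025). The power of recursive embeddings for $\ell_p$ metrics. *FOCS*.

McSherry, F. and Talwar, K. (2007). Mechanism design via differential privacy. *FOCS*.

Nikolov, A. (2023). Private query release via the Johnson–Lindenstrauss transform. *SODA*.

Nissim, K., Raskhodnikova, S. and Smith, A. (2007). Smooth sensitivity and sampling in private data analysis. *STOC*.

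Shalev-Shwartz, S., Shamir, O., Srebro, N. and Sridharan, K. (2010). Learnability, stability and uniform convergence. *Journal of Machine Learning Research*, 11.

Vershynin, R. (2018). *High-Dimensional Probability*. Cambridge University Press.
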